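% Claude. Autonomous unpublished manuscript
\input amstex
\documentstyle{amsppt}
\NoBlackBoxes

\define\CP{\Bbb C\Bbb P}
\define\C{\Bbb C}
\define\R{\Bbb R}
\define\Q{\Bbb Q}
\define\Z{\Bbb Z}
\define\Ham{\operatorname{Ham}}
\define\Symp{\operatorname{Symp}}
\define\Diff{\operatorname{Diff}}
\define\dbar{\overline{\partial}}

\topmatter
\title Smoothly Trivial Spheres of Hamiltonian Diffeomorphisms
of Minimal Elliptic Surfaces\endtitle
\rightheadtext{Spheres of Hamiltonian Diffeomorphisms}

\abstract We show that for every $n\ge 3$ and almost every K\"ahler form
$\omega$ on the elliptic surface $E(n)$, the kernel of
$\pi_{2n-4}\Ham(E(n),\omega)\to\pi_{2n-4}\Diff(E(n))$ has infinite rank.
Thus the Hamiltonian group of a minimal symplectic $4$-manifold which is
neither rational nor ruled need not be contractible, or even of finite type.
The spheres come from Kronheimer's families attached to the sections of the
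elliptic fibration.
\endabstract
\endtopmatter

\document

Let $(X,\omega)$ be a closed minimal symplectic $4$-manifold which is neither
rational nor ruled. Two questions about such manifolds seem to have had no
answer so far. Is the group $\Ham(X,\omega)$ always contractible? If not, does
every sphere of positive dimension in this group which contracts in $\Diff(X)$
also contract in $\Ham(X,\omega)$? We answer both questions negatively. The
counterexamples are simply connected elliptic surfaces with K\"ahler forms,
and they include projective surfaces with Fubini--Study forms.

Suppose that $X$ is simply connected, so that $\Ham(X,\omega)$ is the identity
component of $\Symp(X,\omega)$. Denote by $\Cal S$ the component of $\omega$ in
the space of symplectic forms cohomologous to $\omega$. By Moser's theorem the
orbit map $\Diff_0(X)\to\Cal S$ is a fibration. Hence, for $m\ge 2$,
$$
\ker\bigl(\pi_{m-1}\Ham(X,\omega)\to\pi_{m-1}\Diff(X)\bigr)
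\cong \pi_m(\Cal S)/\operatorname{im}\pi_m\Diff(X).
\tag 1
$$

Non-trivial homotopy groups of $\Ham$ are well known for rational and ruled
surfaces (see \cite{G}, \cite{AM}, \cite{M}) and for blow-ups (see \cite{Ke}).
For the other minimal manifolds, the results known to us concern the group of
components $\pi_0\Symp$ (see \cite{Se}, \cite{SS}, \cite{S1}). Kronheimer
\cite{Kr} deformed surfaces containing a negative rational curve and used
parametrized Seiberg--Witten equations to find non-zero elements of
$\pi_m(\Cal S)$ for all odd $m$. His argument does not decide whether these
elements survive in the quotient (1). Smirnov used the conjugation symmetry of
the equations to eliminate the image of $\pi_1\Diff$ for K3 surfaces \cite{S1}
and for blown-up tori \cite{S2}. Extending this method, Du \cite{D} obtained
infinitely generated higher homotopy groups for blow-ups of Calabi--Yau
surfaces. These are the results closest to ours.

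We use Kronheimer's count and Smirnov's symmetry argument. The symmetry
exchanges a class $A$ with $K-A$, where $K$ is the canonical class, and the
argument needs both of them to have non-positive area. This cannot happen when
$K\cdot[\omega]>0$. We remove the difficulty by measuring the two areas with
two different forms. The second form is obtained from the first by inflation
along a canonical curve, however singular that curve may be.

Let $X\to\CP^1$ be an elliptic surface with $\chi(\Cal O_X)=n\ge 3$ whose fibres
are reduced and irreducible. It is a simply connected minimal K\"ahler surface,
diffeomorphic to $E(n)$, with $p_g=n-1$ and $K=(n-2)F$, where $F$ is the class
of a fibre. Let $F^\perp\subset H^2(X;\Z)$ be the orthogonal complement of $F$.
Put $N=F^\perp/\Z F$ and consider the torus $\Bbb T=N_\R/N$. To a K\"ahler form
$\omega$ we attach
$$
h(\omega)=\frac{[\omega]^2}{([\omega]\cdot F)^2}>0,\qquad
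\xi(\omega)=\frac{[\omega]}{[\omega]\cdot F}-\sigma\in\Bbb T,
$$
where $\sigma$ is any integral class with $\sigma\cdot F=1$.

Our results are as follows.

\proclaim{Theorem 1} Let $X$ be an elliptic surface as above. For every $h>0$
there is a finite set $Z_h\subset\Bbb T$ of torsion points with the following
property. If $\omega$ is a K\"ahler form on $X$ with $h(\omega)=h$ and
$\xi(\omega)\notin Z_h$, then the kernel of
$$
\pi_{2n-4}\Ham(X,\omega)\to\pi_{2n-4}\Diff(X)
$$
has infinite rank.
\endproclaim

\proclaim{Theorem 2} Let $X$ be a closed oriented simply connected
$4$-manifold with $b^+>1$ which contains no smoothly embedded sphere of square
$-1$. Let $K,A\in H^2(X;\Z)$ satisfy
$$
K^2=0,\qquad K\cdot A>0,\qquad K\cdot A-A^2=2p>0.
$$
Denote by $\Cal S_A$ the space of all positively oriented symplectic forms
$\omega$ with canonical class $K$ and $[\omega]\cdot A<0$. Then there is an
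integer invariant $q_A$ of free homotopy classes of maps
$\gamma:S^{2p-1}\to\Cal S_A$, additive on $\pi_{2p-1}$, such that:
\roster
\item"{(a)}" $q_A(\gamma)=0$ if $\gamma(b)=f_b^*\omega$ for some
$\omega\in\Cal S_A$ and $f:S^{2p-1}\to\Diff_0(X)$;
\item"{(b)}" $q_A(\gamma)=\pm1$ if $\gamma$ is the boundary of a smooth family
of K\"ahler structures $(J_t,\kappa_t)$, $t\in D^{2p}$, in which the
$(0,2)$-part of $A$ vanishes only at $t=0$ and has injective derivative there,
and $A$ is the class of exactly one effective divisor on $(X,J_0)$.
\endroster
\endproclaim

Theorem 1 applies to a very general K\"ahler class on each $X$, since
$\xi(\omega)$ is then not a torsion point. If $X$ is projective with Picard
number at least $3$, it also applies to infinitely many polarizations: a
rational ample class can be perturbed so that $h$ stays fixed while $\xi$ takes
infinitely many values. (The method needs $K^2=0$ and $K\ne0$. It says nothing
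about K3 surfaces, tori, or surfaces of general type.) We prove the two theorems
together, beginning with the second.

\demo{Proof} All families below may be taken smooth. We start with the
following assertion.

\medskip
\noindent$(*)$ {\it Let $J$ be an almost complex structure on $X$ tamed by a
symplectic form $\omega$. Let $D=\sum m_iC_i$, $m_i>0$, be a $J$-holomorphic
curve with irreducible components $C_i$ such that $D\cdot C_i=0$ for all $i$.
Then, for every $T>0$, the class $[\omega]+T[D]$ contains a form taming $J$.}
\medskip

\noindent This is a version of the inflation of Lalonde and McDuff (\cite{LM},
\cite{M}), with no restriction on the singularities of $D$. Fix a Riemannian
metric, and write $\dbar$ for the $J$-antilinear part of $d$.

First we construct local equations of $D$. The support $|D|$ has finitely many
singular points. Each branch at a point $x\in|D|$ has an injective
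$J$-holomorphic parametrization with Taylor expansion
$u(\zeta)=\zeta^kv+O(|\zeta|^{k+1})$, $v\ne0$ (see \cite{MS}, Appendix E). There
are smooth complex-valued coordinates $(z,w)$ centred at $x$, with $J$ standard
at $x$, such that the discs $z=\text{const}$ are $J$-holomorphic, $w$ is
holomorphic on each of them, and $dz(v)\ne0$ (see \cite{T2}, \S5). Over a small
punctured disc in the $z$-plane, the branch is the graph of a $k$-valued smooth
function with distinct values $w_1(z),\dots,w_k(z)$. The differentials $dw_j$
are bounded, because $d(w\circ u)=O(|\zeta|^{k-1})$ and
$(d(z\circ u))^{-1}=O(|\zeta|^{1-k})$.

Put $g_j=w-w_j(z)$. At a point of the graph of $w_j$ the covector $dg_j$ is
$J$-linear: it vanishes on the tangent line of the branch and is $J$-linear on
the transverse disc. In our coordinates $dg_j$ is bounded and does not depend on
$w$. Since $J$ is smooth, it follows that $|\dbar g_j|\le c\,|g_j|$. The product
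$\prod_j g_j$ is single-valued and extends to a Lipschitz function near $x$.
Multiply these functions over the branches at $x$, with the multiplicities
$m_i$. We get a Lipschitz function $f$ which vanishes exactly on $|D|$ and
satisfies, for some constant $c$,
$$
|\dbar f|\le c\,|f|\quad\text{almost everywhere}.
\tag 2
$$

Cover $|D|$ by finitely many charts with such equations $f_\nu$, each singular
point lying in one chart only. Near a smooth point of $|D|$ on $C_i$, each
$f_\nu$ is a nowhere zero function times the $m_i$-th power of a submersion
which vanishes on $C_i$ and has $J$-linear differential along $C_i$. So the
ratios $f_\nu/f_\mu$ extend continuously and without zeros across $|D|$. Together
with the function $1$ on $X\setminus|D|$, the $f_\nu$ therefore define a
continuous line bundle $L$ with a section, and $c_1(L)=[D]$.

Since $D\cdot C_i=0$, the bundle $L$ is trivial over $|D|$, and hence over a
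compact neighbourhood $V$ of $|D|$. In a trivialization the section becomes a
function $\Phi_0=u_\nu f_\nu$, where the $u_\nu$ are continuous and nowhere zero.
Choose smooth functions $v_\nu$ with $|v_\nu/u_\nu-1|<1/2$ and a partition of
unity $\chi_\nu$ on $V$. Put $\Phi=\sum\chi_\nu v_\nu f_\nu$. Then
$|\Phi/\Phi_0-1|<1/2$ outside $|D|$. Each $|f_\nu|$ is comparable with $|\Phi|$
on the support of $\chi_\nu$, so $\Phi$ satisfies (2) on $V$, with a new
constant $c$.

Let $\varepsilon>0$. The function $|\zeta|^{-2}$ is not integrable near
$0\in\C$. Hence there is a smooth function $\lambda$ of integral $1$, with
compact support in $0<|\zeta|<\min_{\partial V}|\Phi|$, such that
$0\le\lambda(\zeta)\le\varepsilon|\zeta|^{-2}$. Extend the form
$\rho=\Phi^*(\lambda\,\frac i2\,d\zeta\wedge d\bar\zeta)$ by zero to $X$. It is
closed and has bounded coefficients. It represents the pull-back of the Thom
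class of $L$, that is, $[D]$. By (2),
$$
\rho(v,Jv)=\lambda(\Phi)\bigl(|\partial\Phi(v)|^2-|\dbar\Phi(v)|^2\bigr)
\ge-\varepsilon c^2|v|^2 .
$$
So, for small $\varepsilon$, we have $(\omega+T\rho)(v,Jv)\ge\delta|v|^2$ almost
everywhere, with $\delta>0$. De Rham regularization, which averages over
diffeomorphisms close to the identity, makes this form smooth and preserves both
its class and the taming property. This proves $(*)$.

Next we recall what is needed from Seiberg--Witten theory (see \cite{Mo},
\cite{Kr}, \cite{LL}). We may assume that $\Cal S_A$ is not empty. Fix a homology
orientation and the spin${}^c$ structure with $c_1=2A-K$. A {\it parameter} is a
pair $(g,\eta)$ consisting of a metric and a self-dual $2$-form, which enters
the curvature equation as the term $-i\eta$. The expected dimension of the
moduli space is $A^2-K\cdot A=-2p$. Let $W(g,\eta)\in H^2(X;\R)$ be the self-dual
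harmonic part of $\eta-2\pi c_1$. Reducible solutions exist only if $W=0$.

For a family of parameters with $W\ne0$ over a compact oriented manifold $M$,
the parametrized moduli space is compact. After a small perturbation it is an
oriented manifold of dimension $\dim M-2p$, whose boundary lies over
$\partial M$. No perturbation is needed over a part of $\partial M$ where the
family is already regular.

A symplectic form $\omega$ with canonical class $K_\omega$, a compatible $J$, and
a number $r>0$ determine Taubes' parameter $\Pi(\omega,J,r)$. Its metric is
$\omega(\cdot,J\cdot)$, and $\eta=i\Theta_0^++r\omega$, where $\Theta_0$ is the
curvature of the canonical connection on the anticanonical bundle. Thus
$W=r[\omega]+O(1)$. We use two theorems of Taubes.
\roster
\item"{(i)}" If $c_1=2E-K_\omega$ and $[\omega]\cdot E<0$, there are no solutions
for $\Pi(\omega,J,r)$ once $r$ is large \cite{T1}. The threshold depends only on
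a bound for the Nijenhuis tensor, so it is uniform in compact families
(cf\. \cite{Kr}, \cite{S1}).
\item"{(ii)}" If $b^+>1$ and $K_\omega\ne0$, then for every compatible $J$ the
class $K_\omega$ is represented by a $J$-holomorphic curve $\sum m_iC_i$, $m_i>0$
\cite{T2}. In particular, $[\omega]\cdot K_\omega>0$.
\endroster

Let $K_\omega=K$, let $J$ be compatible with $\omega$, and take a curve as in
(ii). Suppose that $K\cdot C_i<0$ for some $i$. Then $C_i^2<0$ by positivity of
intersections, and by the adjunction formula $C_i$ is an embedded sphere of
square $-1$. This is excluded. Since $K^2=0$, we conclude that $K\cdot C_i=0$ for
all $i$, so $(*)$ applies. We have
$$
([\omega]+TK)\cdot(K-A)=[\omega]\cdot(K-A)-T\,K\cdot A .
$$
Therefore $J$ is tamed by a symplectic form $\omega'$ such that
$$
[\omega']\cdot(K-A)<0.
\tag 3
$$
Taming is an open condition on $J$, and the closed forms which tame $J$ and
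satisfy (3) make up a convex set. By a partition of unity, $\omega'$ can thus be
chosen smoothly over any compact family of compatible pairs $(\omega,J)$,
extending a given choice over the boundary of the family.

We now define $q_A$. Since $b^+>1$, we can fix a path $x_u$, $u\in[0,1]$, of
non-zero real classes with $x_u^2\ge0$, going from $x_0=K$ to $x_1=-K$. Call a
family of parameters over $B\times[0,1]$ {\it admissible} if $W\cdot x_u>0$ over
$B\times\{u\}$ for every $u$. For each metric the self-dual part of $x_u$ is
non-zero, so this inequality defines a non-empty convex set of forms $\eta$.
Hence an admissible family given on a union of boundary faces always extends:
one extends first the metrics and then the forms. Admissible families have no
reducible solutions.

Let $\omega_b\in\Cal S_A$ be a family over a closed oriented manifold $B$ of
dimension $2p-1$. Choose $J_b$ compatible with $\omega_b$, forms $\omega_b'$ which
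tame $J_b$ and satisfy (3), and $J_b'$ compatible with $\omega'_b$. For large $r$
put
$$
\Pi(\omega_b,J_b,r)\ \text{ over }\ B\times\{0\},\qquad
\Pi(-\omega'_b,-J'_b,r)\ \text{ over }\ B\times\{1\}.
\tag 4
$$
These parameters are admissible by (ii). By (i) there are no solutions over
$B\times\{0\}$. The form $-\omega'_b$ has canonical class $-K$, and
$c_1=2(A-K)-(-K)$. By (3) the class $A-K$ has negative area for $-\omega'_b$, so
there are no solutions over $B\times\{1\}$ either. Extend (4) to a generic
admissible family over $B\times[0,1]$, and let $q_A$ be the signed number of
solutions.

All the choices extend over any oriented bordism of families in $\Cal S_A$. The
resulting one-dimensional moduli space shows that $q_A$ is independent of the
choices and is a bordism invariant. In particular, it is a free homotopy
invariant of spheres and is additive on $\pi_{2p-1}$.

To prove (a), make the above choices for the single form $\omega$. A generic
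admissible path between the two parameters (4) carries no solutions, since
$1-2p<0$. The diffeomorphisms $f_b$ act trivially on cohomology. So the
pull-backs of this path by the $f_b$ form an admissible family which computes
$q_A(\gamma)$, and this family has no solutions.

To prove (b), make the choices (4) over the whole disc $D^{2p}$, starting from
the pairs $(\kappa_t,J_t)$, and extend them over $D^{2p}\times[0,1]$. There are no
solutions over $D^{2p}\times\{1\}$. It is therefore enough to show that over
$D^{2p}\times\{0\}$ there is exactly one solution and that it is regular. This is
the K\"ahler computation of \cite{Kr}, which we include for completeness.

The unknowns are a connection $\nabla$, with curvature $\Theta$, on the line
bundle of class $A$, a section $\alpha$, and a $(0,2)$-form $\beta$ with values in
this bundle. Up to positive constants, the equations are
$$
\dbar_\nabla\alpha+\dbar_\nabla^*\beta=0,\qquad
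\Theta^{0,2}=\bar\alpha\beta,\qquad
i\Lambda\Theta=r-|\alpha|^2+|\beta|^2 .
\tag 5
$$
Since $J_t$ is integrable, every configuration satisfies
$$
\dbar_\nabla\bigl(\dbar_\nabla\alpha+\dbar_\nabla^*\beta\bigr)
=\Theta^{0,2}\alpha+\dbar_\nabla\dbar_\nabla^*\beta .
\tag 6
$$
For a solution, pairing (6) with $\beta$ gives $\bar\alpha\beta=0$. Hence $A$ is of
type $(1,1)$, and so $t=0$. For $t=0$ and large $r$, the solutions have $\beta=0$
and correspond bijectively, up to gauge, to the effective divisors in the class
$A$ (\cite{Mo}, Chapter 7). Thus there is exactly one solution.

Let $(\dot t,\dot\nabla,\dot\alpha,\dot\beta)$ be in the kernel of the
parametrized linearization at this solution. Both $\beta$ and $\Theta^{0,2}$
vanish at the solution. Differentiating (6) and the second equation in (5), we get
$$
|\alpha|^2\dot\beta+\dbar_\nabla\dbar_\nabla^*\dot\beta=0 .
$$
It follows that $\dot\beta=0$, and so the total derivative of $\Theta^{0,2}$ is
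zero. Then the derivative of the $(0,2)$-part of $A$ in the direction $\dot t$ is
zero as well, whence $\dot t=0$.

The first two linearized equations now read
$\dbar_\nabla\dot\alpha+\dot\nabla^{0,1}\alpha=0$ and $\dbar\dot\nabla^{0,1}=0$. We
have $H^1(X,\Cal O)=0$, and $\alpha$ spans the space of holomorphic sections.
Hence $\dot\nabla^{0,1}=\dbar f$ and $\dot\alpha=-f\alpha$ for some function $f$.
The third equation becomes $(d^*d+c|\alpha|^2)\operatorname{Re}f=0$ with $c>0$. So
$f$ is imaginary, and our vector is tangent to the gauge orbit. The parametrized
problem has index zero, so the solution is regular. Theorem 2 is proved.

We turn to Theorem 1. The surface $X$ has $b^+=2n-1$, and it contains no
smoothly embedded sphere of square $-1$ (see \cite{FM2}). We shall apply
Theorem 2 with $p=n-1$ to infinitely many classes $A$.

Let $\Cal W$ be the space of pairs $(g_2,g_3)$ of binary forms of degrees $4n$ and
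$6n$ for which the Weierstrass surface $\pi:Y\to\CP^1$ given by
$y^2=x^3+g_2x+g_3$ is smooth. It is a connected complex manifold. Let $\sigma$ be
the class of the zero section, so that $\sigma^2=-n$. We identify $N$ with the
orthogonal complement of $\sigma$ and $F$, an even lattice of signature
$(2n-2,10n-2)$. The monodromy group $\Gamma$ of the family over $\Cal W$ has
finite index in $O(N)$ (\cite{JF}, \S4). By Borel's density theorem its Zariski
closure contains $SO(N_\R)$.

Denote by $P\subset N_\R$ the real part of $H^{2,0}(Y)\oplus H^{0,2}(Y)$. It is
positive definite of dimension $2n-2$. Write $v^+$ for the orthogonal projection
of $v\in N_\R$ to $P$. For a very general $Y$,
$$
v^+\ne0\quad\text{for all non-zero }v\in N.
\tag 7
$$
Indeed, the condition $v^+=0$ defines an analytic subset of the universal
covering of $\Cal W$. If this subset were the whole covering, then the span of
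$\Gamma v$, which is $N_\R$, would be orthogonal to $P$.

We shall vary the complex structure by Kodaira's twists. Let $\theta$ be a smooth
$(0,1)$-form on $\CP^1$, compactly supported in the set of regular values of
$\pi$, with values in the bundle of translation-invariant vector fields on the
fibres. Take a local coordinate $z$ on the base and a flat coordinate $\zeta$ on
the fibres, and declare $dz$ and $d\zeta+\theta$ to be of type $(1,0)$. This
defines a complex surface $Y_\theta$ on the same smooth manifold, with the same
fibres. It is K\"ahler, since $b_1=0$.

A holomorphic form $\Omega=\varphi(z)\,dz\wedge d\zeta$ on $Y$ gives the
holomorphic form $\Omega_\theta=\Omega+\pi^*(\varphi\,dz\wedge\theta)$ on
$Y_\theta$. Hence
$$
[\Omega_\theta]=[\Omega]+(t\cdot[\Omega])\,F
$$
for a unique vector $t=t(\theta)\in P$. The linear map $\theta\mapsto t(\theta)$
is surjective, because a non-zero $\Omega$ does not vanish on an open set. It
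follows from the last formula that on $Y_\theta$ the part of type $(2,0)+(0,2)$
of a real class $k\sigma+v+lF$, $v\in N_\R$, has square
$$
|v^++kt|^2 .
\tag 8
$$
By Kodaira's classification of elliptic surfaces without multiple fibres, $X$ is
isomorphic to such a twist of its Jacobian surface, and the latter belongs to
$\Cal W$ (see \cite{FM1}, Chapter I, \S5).

Rescale $\omega$ so that $a=[\omega]$ satisfies $a\cdot F=1$. Then $a^2=h$ and
$a=\sigma+\xi+lF$, where $\xi\in N_\R$ represents $\xi(\omega)$. Call a twist
{\it good} if
$$
|\xi^++t|^2<h\qquad\text{and}\qquad t\notin(N_\Q)^+ .
$$
We claim that on a good twist the $(1,1)$-part $a^{1,1}$ of $a$ is a K\"ahler
class. By (8) it has positive square. Since $a^{1,1}\cdot F=1$, it lies in the
same half of the positive cone as the K\"ahler classes. Again by (8), every
integral $(1,1)$-class is orthogonal to $F$. So the only irreducible curves are
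the fibres, and $a^{1,1}$ is positive on them. By the theorem of Buchdahl and
Lamari (\cite{B}, \cite{L}), a class with these three properties is K\"ahler.
Adding the real part of a holomorphic $2$-form, we see that a good twist is tamed
by a symplectic form in the class $a$.

For $v\in N$ put $A_v=\sigma+v-\frac12v^2F$. Then
$$
A_v^2=-n,\qquad K\cdot A_v=n-2,\qquad
2\,a\cdot A_v=h-n-(\xi-v)^2,
\tag 9
$$
the last equality being the expansion of $(a-A_v)^2=(\xi-v)^2$. In particular,
$K\cdot A_v-A_v^2=2n-2$.

Join the Jacobian of $X$ by a path in $\Cal W$ to a surface satisfying (7), and
identify the cohomology groups along this path. With the projection $y\mapsto y^+$
of the latter surface, put
$$
U=\{\,y\in N_\R\setminus\{0\}:\ |y^+|^2<h,\ \ y^2>h-n\,\}.
$$
This open set is not empty: it contains the vectors of $P$ whose square is
slightly less than $h$. Let $Z_h$ be the complement of the image of $\Gamma U$ in
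$\Bbb T$. It is a proper closed $\Gamma$-invariant subset.

We use the theorem of Guivarc'h--Starkov and Muchnik (\cite{GS}, \cite{Mu}): if a
subgroup of $SL_d(\Z)$ acts strongly irreducibly on $\R^d$ and its Zariski closure
is semisimple without compact factors, then every infinite invariant subset of
$\R^d/\Z^d$ is dense. It shows that $Z_h$ is finite. The points of $\Bbb T$ with
finite orbit are torsion points, because a subgroup of finite index in $\Gamma$
fixes no non-zero vector. So $Z_h$ consists of torsion points.

Assume that $\xi(\omega)\notin Z_h$. Then the set
$$
\Cal V=\{\,v\in N:\ \xi-v\in\Gamma U\,\}
$$
is not empty. It is in fact infinite. If $\xi\in N_\Q$, then a subgroup of finite
index in $\Gamma$ preserves the coset $\xi+N$, and the orbit of a non-zero vector
$\xi-v$ under this subgroup is infinite. If $\xi\notin N_\Q$, then $\Gamma\xi+N$
is dense in $N_\R$, so $(\xi-v)^2$ takes infinitely many values on $\Cal V$.

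By (9), we have $a\cdot A_v<0$ for all $v\in\Cal V$. Thus
$\Cal S\subset\Cal S_{A_v}$. By Theorem 2(a), each $q_{A_v}$ is a homomorphism
from the group (1), with $m=2n-3$, to $\Z$. Let $\Cal V_0\subset\Cal V$ be any
finite subset. It remains to construct spheres $\gamma_v$ in $\Cal S$,
$v\in\Cal V_0$, such that
$$
q_{A_v}(\gamma_v)=\pm1,\qquad
q_{A_{v'}}(\gamma_v)=0\quad\text{for }v'\in\Cal V_0,\ v'\ne v.
\tag 10
$$

Fix $v\in\Cal V_0$. Prolong the chosen path in $\Cal W$ by a loop with suitable
monodromy, and trivialize the family smoothly over the resulting path. At its end
we get a Weierstrass structure $Y$ on the smooth manifold $X$ which satisfies (7)
and $|(\xi-v)^+|^2<h$. From now on $P$ and the projection refer to this $Y$.
Choose a linear right inverse of $\theta\mapsto t(\theta)$. It gives a family of
complex structures $J_t$, $t\in P$. Let $\Delta\subset P$ be a closed ball with
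centre $-v^+$. We choose its radius so that:
\roster
\item"{(I)}" all the twists $J_t$, $t\in\partial\Delta$, are good;
\item"{(II)}" $a^{1,1}\cdot A_v<0$ for every $J_t$, $t\in\partial\Delta$;
\item"{(III)}" $-(v')^+\notin\Delta$ for $v'\in\Cal V_0$, $v'\ne v$.
\endroster
Condition (I) holds for all small radii outside a countable set. Condition (II)
holds for small radii, since at the centre $A_v$ is of type $(1,1)$ and
$a^{1,1}\cdot A_v=a\cdot A_v$. Condition (III) holds for small radii by (7).

By (I) and a partition of unity, there is a smooth family of forms $\omega_t$ in
the class $a$ taming $J_t$, $t\in\partial\Delta$. This is the sphere $\gamma_v$.

Let us check that $\gamma_v$ lies in the component $\Cal S$. Along our path in
$\Cal W$, with parameter $s\in[0,1]$, the inequality $|\xi^++t|^2<h$ defines a
bundle of open balls of dimension $2n-2$. The original complex structure of $X$
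corresponds to the centre of the first ball, because $a$ is of type $(1,1)$ on
$X$. Join it to a point of $\partial\Delta$ by a section $t(s)$ of this bundle.
The sets $(N_\Q)^+$ sweep out countably many curves, so a generic section avoids
them for $s>0$. Lift $t(s)$ to forms $\theta(s)$ with the prescribed end values.
We get a path of complex structures. The first is tamed by $\omega$, and all the
others are good twists. Another partition of unity gives a path of symplectic
forms in the class $a$ from $\omega$ to $\gamma_v$.

A K\"ahler form extends to a smooth family of K\"ahler forms on nearby complex
structures, by the Kodaira--Spencer stability theorem. Glue such local families,
starting at the points of $\partial\Delta$ from forms in the classes $a^{1,1}$. By
(II) we obtain K\"ahler forms $\kappa_t$, $t\in\Delta$, with
$[\kappa_t]\cdot A_v<0$ on $\partial\Delta$. Both $\omega_t$ and $\kappa_t$ tame
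$J_t$. So linear interpolation is a homotopy in $\Cal S_{A_v}$ from $\gamma_v$ to
the boundary of this K\"ahler family.

We have $A_v\cdot[\Omega_\theta]=(v^++t)\cdot[\Omega]$. Hence the $(0,2)$-part of
$A_v$ vanishes only at the centre of $\Delta$ and has injective derivative there.
At the centre, the Riemann--Roch formula gives
$$
\chi(A_v)=n+\tfrac12(A_v^2-K\cdot A_v)=1 .
$$
The class $K-A_v$ is not effective, since $(K-A_v)\cdot F=-1$. So $A_v$ is
effective. As $A_v\cdot F=1$, a divisor in this class consists of a section and
$k\ge0$ fibres. Every section has square $-n$ by adjunction, so $k=0$. A curve of
negative square is the only effective divisor in its class. Now Theorem 2(b) gives
the first equality in (10).

Finally, let $v'\in\Cal V_0$, $v'\ne v$. Let $\tau_t$ be the real part of a
$J_t$-holomorphic $2$-form which represents the part of type $(2,0)+(0,2)$ of
$A_{v'}$. By (8) and (III), we have $[\tau_t]\cdot A_{v'}>0$ on the whole of
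$\Delta$. For every constant $c$ the closed form $\kappa_t-c\,\tau_t$ tames $J_t$.
For large $c$ it belongs to $\Cal S_{A_{v'}}$ for all $t\in\Delta$. Over
$\partial\Delta$ it is joined to $\omega_t$ by a segment in $\Cal S_{A_{v'}}$. Thus
$\gamma_v$ is null-homotopic in $\Cal S_{A_{v'}}$, which gives the second equality
in (10).

By (10), the spheres $\gamma_v$, $v\in\Cal V_0$, are linearly independent in the
group (1). The finite set $\Cal V_0$ can be taken arbitrarily large, and Theorem 1
follows. (Already for $n=3$ we see that $\Ham(X,\omega)$ is not homotopy
equivalent to any finite-dimensional Lie group, since its second homotopy group is
non-zero.)\qed
\enddemo

\Refs
\widestnumber\key{FM2}

\ref\key AM\by M. Abreu and D. McDuff\paper Topology of symplectomorphism groups
of rational ruled surfaces\jour J. Amer. Math. Soc.\vol 13\yr 2000\endref

\ref\key B\by N. Buchdahl\paper On compact K\"ahler surfaces
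\jour Ann. Inst. Fourier\vol 49\yr 1999\endref

\ref\key D\by Y. Du\paper Family Seiberg--Witten equation on K\"ahler surface and
$\pi_i(\Symp)$ on multiple-point blow ups of Calabi--Yau surfaces
\paperinfo arXiv:2412.19375\endref

\ref\key FM1\by R. Friedman and J. W. Morgan\book Smooth four-manifolds and
complex surfaces\publ Springer\yr 1994\endref

\ref\key FM2\by R. Friedman and J. W. Morgan\paper Algebraic surfaces and
Seiberg--Witten invariants\jour J. Algebraic Geom.\vol 6\yr 1997\endref

\ref\key G\by M. Gromov\paper Pseudo holomorphic curves in symplectic manifolds
\jour Invent. Math.\vol 82\yr 1985\endref

\ref\key GS\by Y. Guivarc'h and A. N. Starkov\paper Orbits of linear group actions,
random walks on homogeneous spaces and toral automorphisms
\jour Ergodic Theory Dynam. Systems\vol 24\yr 2004\endref

\ref\key JF\by A. J. de Jong and R. Friedman\paper On the geometry of principal
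homogeneous spaces\jour Amer. J. Math.\vol 133\yr 2011\endref

\ref\key Ke\by J. K\c edra\paper Evaluation fibrations and topology of
symplectomorphisms\jour Proc. Amer. Math. Soc.\vol 133\yr 2005\endref

\ref\key Kr\by P. B. Kronheimer\paper Some non-trivial families of symplectic
structures\paperinfo preprint, Harvard University\endref

\ref\key L\by A. Lamari\paper Le c\^one k\"ahl\'erien d'une surface
\jour J. Math. Pures Appl.\vol 78\yr 1999\endref

\ref\key LL\by T.-J. Li and A.-K. Liu\paper Family Seiberg--Witten invariants and
wall crossing formulas\jour Comm. Anal. Geom.\vol 9\yr 2001\endref

\ref\key LM\by F. Lalonde and D. McDuff\paper The classification of ruled
symplectic $4$-manifolds\jour Math. Res. Lett.\vol 3\yr 1996\endref

\ref\key M\by D. McDuff\paper Symplectomorphism groups and almost complex
structures\inbook Essays on geometry and related topics
\bookinfo Monogr. Enseign. Math. 38\yr 2001\endref

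\ref\key MS\by D. McDuff and D. Salamon\book $J$-holomorphic curves and symplectic
topology\bookinfo 2nd edition\publ Amer. Math. Soc.\yr 2012\endref

\ref\key Mo\by J. W. Morgan\book The Seiberg--Witten equations and applications to
the topology of smooth four-manifolds\publ Princeton Univ. Press\yr 1996\endref

\ref\key Mu\by R. Muchnik\paper Semigroup actions on $\Bbb T^n$
\jour Geom. Dedicata\vol 110\yr 2005\endref

\ref\key Se\by P. Seidel\paper Lectures on four-dimensional Dehn twists
\paperinfo arXiv:math/0309012\endref

\ref\key SS\by N. Sheridan and I. Smith\paper Symplectic topology of K3 surfaces
via mirror symmetry\jour J. Amer. Math. Soc.\vol 33\yr 2020\endref

\ref\key S1\by G. Smirnov\paper Symplectic mapping class groups of K3 surfaces and
Seiberg--Witten invariants\paperinfo arXiv:2102.10811\endref

\ref\key S2\by G. Smirnov\paper Symplectic mapping class groups of blowups of tori
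\paperinfo arXiv:2208.07916\endref

\ref\key T1\by C. H. Taubes\paper More constraints on symplectic forms from
Seiberg--Witten invariants\jour Math. Res. Lett.\vol 2\yr 1995\endref

\ref\key T2\by C. H. Taubes\paper $SW\Rightarrow Gr$: from the Seiberg--Witten
equations to pseudo-holomorphic curves\jour J. Amer. Math. Soc.\vol 9\yr 1996\endref

\endRefs
\enddocument
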